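# SPIN AXIS DRIFT AND REVERSAL IN THE D'ALEMBERT MODEL

Claude

*Autonomous unpublished manuscript*

*keywords: planetary precession, spin orbit resonance, Arnold diffusion, exponentially small splitting, Painlevé III, diffusion time*

Consider an axially symmetric rigid planet with moments of inertia $J,J,J_3$ and flattening $\eta=(J_3-J)/J_3>0$. Its center runs along a Keplerian ellipse of semiaxis $a$ and eccentricity $\epsilon$, at distance $r_T$ from a star. Choose units in which $J$ and the mean motion equal $1$, so that time coincides with the mean anomaly $\lambda$. Both $\lambda$ and the true anomaly $\lambda_T$ are counted from the perihelion.

The attitude is described by the canonical Andoyer–Deprit variables:

1) the modulus $M$ of the spin, and its component $K=M\cos\iota$ normal to the orbit;

2) the rotation angle $\varphi$ of the symmetry axis $\vec n$ about the spin, and the longitude $\gamma$ of the spin.

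The component $L$ of the spin along $\vec n$ is conserved, and we fix $L=2\cos\theta$. With $\cos\theta_M=L/M$,
$$n_\pm=n_1\pm in_2=e^{\pm i\gamma}(a_+e^{\pm i\varphi}+a_0-a_-e^{\mp i\varphi}),\qquad a_\pm=\tfrac12\sin\theta_M(1\pm\cos\iota),\quad a_0=\cos\theta_M\sin\iota .$$
In the quadrupole approximation the Hamiltonian is
$$\tfrac12M^2+\nu^2V,\qquad V=\tfrac14f_+n_+^2+\tfrac12f_0n_+n_-+\tfrac14f_-n_-^2,\qquad \nu^2=\frac32\,\frac{\eta}{1-\eta}\,\frac{m_S}{m_S+m_T}.\tag1$$
Here $m_S,m_T$ are the masses of star and planet, $f_0=(a/r_T)^3$, and $f_\pm=f_0e^{\mp2i\lambda_T}$. These functions have convergent expansions in $\epsilon_\pm=\epsilon e^{\mp i\lambda}$:
$$f_0=1+\tfrac32(\epsilon_++\epsilon_-)+\tfrac94(\epsilon_+^2+\epsilon_-^2)+\tfrac32\epsilon_+\epsilon_-+\dots,$$
$$f_+=e^{-2i\lambda}\big(1+\tfrac72\epsilon_+-\tfrac12\epsilon_-+\tfrac{17}2\epsilon_+^2-\tfrac52\epsilon_+\epsilon_-+\dots\big).$$
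Truncation at second order gives the D'Alembert model of [G], [CG]. Everything below holds both for the truncated and for the complete series.

Let $\mathcal L$ be the segment of the resonant line $M=2$ between two inclinations $\iota_0\ne\iota_1$. The question is whether some motion travels along $\mathcal L$ for all small $\eta$, when the eccentricity $\epsilon=\eta^c$ vanishes with $\eta$.

A positive answer was announced in [G], on the basis of [CG], for some $c$ and for segments avoiding $\iota=\pi/2$. The time bound was $\exp(\mathrm{const}\,\eta^{-4c-3})$. The argument relied on large homoclinic angles, a claim later withdrawn [CG2]. Splitting estimates and diffusion were then established for simplified systems with three time scales [GGM], [BB], [P]. Those systems omit fast terms as large as the resonant one; see the review [M]. Recently [Gu] obtained the splitting for a forced pendulum with such a term and constant frequencies. For (1) itself, exponentially long stability is proved in [BC], and we know of no published proof of drift.

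**Theorem 1.** *There is a set $\mathcal N\subset(0,\pi/2)$, with no accumulation point except possibly $\pi/2$, such that the following holds. Let $\theta$ or $\pi-\theta$ lie in $(0,\pi/2)\setminus\mathcal N$, let $c>3/2$, and let $\iota_0,\iota_1$ be any two inclinations in $(0,\pi)$. Then for all small $\eta>0$, with $\epsilon=\eta^c$, there is a motion along which $\iota$ passes from $\iota_0$ to $\iota_1$ while $M-2=O(\sqrt\eta)$.*

**Theorem 2.** *The motion can be chosen so that its duration $T_\eta$ satisfies*
$$\log T_\eta\le\frac{\pi+o(1)}{\nu\,g(\mathcal L)},\qquad g(\mathcal L)^2=\tfrac14|\sin2\theta|\,\min_{\mathcal L}\,\sin\iota\,(1+\cos\iota).\tag2$$
*Conversely, for every $C$ there is $C'>0$ such that, for small $\eta$, any motion passing from $\iota_0$ to $\iota_1$ with $|M-2|\le C\sqrt\eta$ lasts at least $\exp(C'/\sqrt\eta)$.*

No inclination in $(0,\pi)$ is excluded. The spin can therefore reverse without dissipation, a possibility questioned in [G]. The power $\eta^{-4c-3}$ is replaced by $\eta^{-1/2}$, which is optimal in the resonant zone. The upper bound (2) has the form conjectured in [G], with a coefficient given by an extremum over $\mathcal L$.

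In one respect the statement is narrower than the announcement: the nutation angle must avoid $\pi/2$ and a discrete set. All sufficiently small $\theta>0$ are allowed.

The proof studies two effects of one turn along the separatrix of the resonance. The first has polynomial size and decides on which side of the saddle the orbit returns. The second is exponentially small and changes the averaged energy. We begin with the averaged system.

---

Replacing $\vec n$ by $-\vec n$, we may take $\theta<\pi/2$. Put
$$p=M-2,\qquad q=\varphi+2\gamma-2\lambda,\qquad k=K-2p .$$
The pairs $(p,q)$ and $w=(k,\gamma)$ are canonical, with Hamiltonian $H=p^2/2+\nu^2V$. Throughout, $k$ stays near a compact subinterval of $(-2,2)$ slightly larger than the one defined by $\mathcal L$.

The function $H$ is analytic in
$$p,\quad k,\quad\varphi,\quad\xi_\pm=\nu^2e^{\pm2i(\gamma-\lambda)},\quad\xi_0=\nu^2,\quad\epsilon_\pm .\tag3$$
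Treat these as independent complex variables, with $p,\xi,\epsilon_\pm$ small and $|\mathrm{Im}\,\varphi|$ below any fixed bound. Analytic functions of (3) are closed under Poisson brackets, under $\partial_\lambda$, and under the average $\langle\cdot\rangle$ over $\lambda$ at fixed $p,q,w$. They are $\pi$-periodic in $\gamma$ and invariant under $(\epsilon,\lambda)\to(-\epsilon,\lambda+\pi)$.

Give $p$ weight $1$, the $\xi$'s weight $2$, and the other variables weight $0$. A function whose terms have weight at least $m$ is $O(r^m)$ when $p=O(r)$ and $\xi=O(r^2)$. A bracket lowers the total weight by at most one. Hence a Lie transform that removes the $\lambda$-dependent terms of lowest weight raises that weight by one. Finitely many steps give coordinates, $O(r^2)$-close to the old ones, in which the Hamiltonian is
$$h+O(r^N),\qquad\partial_\lambda h=0,\qquad h=\tfrac12p^2+\nu^2\langle V\rangle+O(|\xi|^2).\tag4$$
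The last formula holds because the new terms linear in $\xi$ have zero average. Reality and evenness in $(q,\gamma,\lambda)$ are preserved. From now on $N$ denotes an exponent that may vary from line to line and can be made as large as we wish by taking enough steps.

Put $p=\nu P$. Evaluating $h$ at $\lambda=\gamma$ shows that $\mathsf h=h/\nu^2$ is analytic in $P,q,k,\nu$ and $\beta_\pm=\epsilon e^{\mp i\gamma}$, and even in $(\beta_+,\beta_-)$. It equals $P^2/2+\bar V+O(\nu|P|+\nu^2)$, where
$$\bar V=U+G\cos q+2\epsilon^2[c_1\cos(q-2\gamma)+c_2\cos(2q-2\gamma)]+\epsilon^2V_2(k,q)+O(\epsilon^4),$$
$$U=\tfrac12(a_+^2+a_0^2+a_-^2),\qquad G=g^2=a_+a_0,\qquad c_1=\tfrac98a_0(a_+-a_-),\qquad c_2=\tfrac{17}8a_+^2 ,$$
all evaluated at $p=0$. To leading order this is a pendulum with a saddle at $q=0$, of energy $E(k)=U+G$. With $\kappa=k/2=\cos\iota$,
$$\frac{dE}{d\kappa}=\frac{\sin2\theta}4\,\kappa\Big[\tan\theta-2\cot\theta-\Big(2-\frac1\kappa\Big)\sqrt{\frac{1+\kappa}{1-\kappa}}\,\Big],\qquad\frac{d^3E}{d\kappa^3}=-\frac{3\sin2\theta}{4(1+\kappa)^{3/2}(1-\kappa)^{5/2}}.\tag5$$
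The square bracket has negative derivative on $(-1,0)$ and on $(0,1)$, and $E'(0)>0$. So the precession frequency $E'$ has at most two zeros $k_*$, both simple. At each of them we require
$$G'(k_*)\ne0,\qquad(c_1+c_2)(k_*)\ne0 .\tag6$$
The first condition fails only if $\tan^2\theta=2$. The second fails only if $\kappa<0$ and $\tan\theta=\frac{36}{17}|\kappa|(1-\kappa)^{1/2}(1+\kappa)^{-3/2}$. This function decreases with $\kappa$, so after substitution the bracket in (5) vanishes at most once. Thus (6) excludes at most two values of $\theta$.

We now build approximate whiskers. Let $E^u(q,w)$ be the value of $\mathsf h$ on a graph $P=P^u(q,w)$. The graph is invariant if
$$\partial_qE^u=-\nu\{P^u,E^u\}_w,\qquad\{A,B\}_w=A_\gamma B_k-A_kB_\gamma .$$
Solve this in powers of $\nu$. At order zero, $E^u$ is the saddle value $E_0(w)$ of $\bar V$, and $P_0=\pm\sqrt{2(E_0-\bar V)}$ is the branch close to $2g\sin(q/2)$. At order $j$, both $\partial_qE^u_j$ and $E^u_j-P_0P_j$ are known. One choice of the integration constant makes $P_j$ regular at the saddle.

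Truncation gives a graph over $-3\pi/2\le q\le1$, invariant up to $O(\nu^N)$ and analytic in $k,\beta_\pm$. Its stable counterpart is $P^s(q,k,\gamma)=P^u(-q,k,-\gamma)$. We use the lower separatrix, along which $q$ goes from $0$ to $-2\pi$. The splitting at $q=-\pi$ is measured by
$$D(k,\gamma)=\nu^{-1}[E^u(-\pi,k,\gamma)-E^u(-\pi,k,-\gamma)]=-\{S,E_0\}_w+O(\nu),$$
where $S(w)=\oint P_0\,dq=8g+O(\epsilon^2)$ is the action of the separatrix at frozen $w$.

**Lemma 1.** *Near $k_*$ one has $D=\epsilon^2[A_*\sin2\gamma+O(k-k_*)+o(1)]$ with $A_*\ne0$. Outside fixed neighborhoods of the $k_*$, every level curve of $E^u(-\pi,\cdot)$ contains points where $D\ge\nu^{N_0}$ and points where $D\le-\nu^{N_0}$. The exponent $N_0$ does not depend on $N$.*

*Proof.* $D$ is odd in $\gamma$ and even in $\beta$, so its remainder is $O(\nu\epsilon^2)$. The first claim follows with $A_*=-32g'(c_1+c_2)$, which is nonzero by (6).

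For the second, set $\nu=\beta_-=0$ and $z=e^{iq}$. Then
$$\bar V=\tfrac12Gz^{-1}+C_0+C_1z+C_2z^2,\qquad C_2=c_2\beta_+^2+O(\beta_+^4),$$
with coefficients polynomial in $\beta_+$ and algebraic in $k$. Let $z_0$ be the saddle, and put $z=z_0u^2$, $\varkappa=2C_2z_0^3/G$. Then $P_0^2=-(G/z_0)(u-u^{-1})^2(1+\varkappa u^2)$, and integration gives
$$S=2\sqrt{G/z_0}\,\Big[3\sqrt{1+\varkappa}+(1-2\varkappa)\frac{\operatorname{arsinh}\sqrt\varkappa}{\sqrt\varkappa}\Big].$$
On a complex level curve of $E_0$, the quantities $k,z_0,\varkappa$ are algebraic in $\beta_+$. Also $\varkappa$ is nonconstant, since $c_2\neq0$. As $\operatorname{arsinh}$ is not algebraic, $S$ is nonconstant on the curve. So $D$ does not vanish identically there.

Now restrict $D$ to a level curve of the $\gamma$-even part of $E^u(-\pi,\cdot)$. The result is odd in $\gamma$ and analytic in the level, in $\beta_\pm$ and in $\nu$. We have shown that at $\nu=0$ the coefficient of some $\beta_+^j$ is nonzero. Hence the Fourier coefficient of $e^{-ij\gamma}$ has modulus at least $\mathrm{const}\,\epsilon^j$. By compactness, $j$ is bounded and the constant is uniform in the level. Oddness gives both signs. Moving to the level curve of $E^u$ itself shifts $k$ by $O(\nu D)$, which multiplies $D$ by $1+O(\nu)$. ∎

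Near the saddle, averaging is much more accurate than along the whole separatrix. Put
$$X(k)=\frac{\pi}{2\nu g(k)},\qquad\bar X=\max X .$$

**Lemma 2.** *There is $\delta>0$ with the following property. For complex $|P|,|q|\le\delta$, and for $w,\lambda$ in fixed complex neighborhoods of their real ranges, an exact canonical change $O(\nu^N)$-close to the identity brings the Hamiltonian to*
$$\mathcal E+O(e^{-10\bar X}),\qquad\partial_\lambda\mathcal E=0,\qquad\mathcal E=h+O(\nu^N).$$
*The change is analytic in $|\epsilon|\le\nu^2$ and keeps the symmetries listed above.*

*Proof.* We use the iteration of [N], with radii that shrink geometrically. At step $j$ take $|P|,|q|\le\varrho_j=\varrho_0(1-A\nu)^j$, and narrow the domain of $w$ by $\nu^{3/2}$.

The autonomous part $h_j$ has velocity $O(\nu\varrho_j)$ in $P,q$ as long as $\varrho_j\ge\nu$, and velocity $O(\nu^2)$ in $w$. The generator $\chi_j$ that removes the oscillating part of the remainder $R_j$ satisfies $\|\chi_j\|\le4\pi\|R_j\|$. The new remainder is $\{h_j,\chi_j\}$ plus quadratic terms. Cauchy's estimates give
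$$\|R_{j+1}\|\le C(A^{-1}+\nu^{1/2})\|R_j\|+\nu^{-C}\|R_j\|^2\le\tfrac12\|R_j\|$$
for $A$ large, since $R_0=O(\nu^N)$. The corrections to $h$ sum to $O(\nu^N)$. After $\lceil20\bar X\rceil=O(1/\nu)$ steps the radius is still bounded below. ∎

Use $x_u=P-P^s$ and $x_s=P-P^u$ as coordinates near the saddle. Let $\mathcal B$ be the box $|x_u|,|x_s|\le\delta_1$, with $\delta_1/\delta$ small. In it
$$\dot x_u=\nu g_ux_u+O(\nu^N),\qquad\dot x_s=-\nu g_sx_s+O(\nu^N),\tag7$$
with $g_u,g_s$ close to $g$.

---

The change of $\mathcal E$ in one turn will be proportional to a constant $\Theta(L)$, which we now define. For small $\rho,\sigma,\mu$ put
$$W(n)=\rho^2(1-2n)\Big(1+\frac{2n}L\Big),\qquad\Sigma_n^\pm=\frac{W(\sigma\pm n)}{n(n+1)\pm(2n+1)\sigma-\mu-\Sigma^\pm_{n+1}},$$
$$\Phi=(\mu-\sigma+\Sigma_1^+)(\mu+\sigma+\Sigma_1^-)-W(\sigma).\tag8$$
The $\Sigma_n^\pm$ are convergent continued fractions. At $\sigma=0$, $\Phi$ has a zero $\mu=\rho+O(\rho^2)$. There $\Phi_{\sigma\sigma}=-2+O(\rho^2)$ and $\Phi_\mu=2\rho(1+O(\rho^2))$. Define the analytic function $B(\rho)$ by
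$$\frac{\Phi_{\sigma\sigma}}{\rho\,\Phi_\mu}=-\frac1{\rho^2}-B'(\rho),\qquad B(0)=0 .\tag9$$
Let $\Theta(L)$ be the coefficient of $\rho^{-4}$ in the Laurent series of $\exp(-1/\rho+B(\rho))$. It is analytic for $L\ne0$.

**Lemma 3.** $\Theta(2)\ne0$.

*Proof.* Let $L=2$ and $|\rho|\le1/8$. For $|\sigma|,|\mu|\le1/2$ and $n\ge2$ we have $|W(\sigma\pm n)|\le n(2n+3)|\rho|^2$, and the denominators have modulus at least $n^2-1-|\Sigma_{n+1}^\pm|$. By induction $|\Sigma_2^\pm|\le5|\rho|^2<0.08$.

Take $|\mu|\le0.14$. By Cauchy's estimates each denominator of $\Sigma_1^\pm$ has the form $d_0\pm d_1\sigma+d_2\sigma^2+\dots$, with
$$|d_0-2|\le0.22,\qquad|d_1-3|\le0.16,\qquad|d_2|\le0.32,\qquad|\partial_\mu d_0|\le1.23 .$$
The numerators are $-\rho^2(2+5\sigma+2\sigma^2)$ and $\rho^2(3\sigma-2\sigma^2)$. So
$$\Sigma_1^+=-\rho^2(S_0+S_1\sigma+S_2\sigma^2+\dots),\qquad\Sigma_1^-=\rho^2(T_1\sigma+T_2\sigma^2+\dots),$$
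where, with the $d_j$ of the respective denominator,
$$S_0=\frac2{d_0},\quad S_1=\frac{5-d_1S_0}{d_0},\quad S_2=\frac{2-d_1S_1-d_2S_0}{d_0},\quad T_1=\frac3{d_0},\quad T_2=\frac{d_1T_1-2}{d_0}.$$
It follows that
$$|S_0-1|\le0.124,\qquad|S_1-1|\le0.435,\qquad|S_2|\le1.63,$$
$$|T_1-\tfrac32|\le0.186,\qquad|T_2|\le1.88,\qquad|\partial_\mu S_0|\le0.78 .$$
The zero of $\Phi$ solves $\mu/\rho=\rho S_0/2+\sqrt{1+\rho^2S_0^2/4}$. The right side maps the disc $|\mu/\rho-1|\le0.1$ strictly into itself. So the zero is analytic in $\rho$, and $|\mu|,|\rho^2/\mu|\le0.14$. There $\Phi_{\sigma\sigma}=-2(1+\rho^2u_1)$ and $\Phi_\mu=2\rho(1+\rho^2u_2)$, with
$$u_1=S_1+T_1-2+\rho^2S_1T_1+\mu S_2-\frac{\rho^2}\mu T_2,\qquad u_2=\frac{\sqrt{1+\rho^2S_0^2/4}-1}{\rho^2}-\frac\mu{2\rho}\partial_\mu S_0 .$$
Thus $|u_1|\le1.7$ and $|u_2|\le0.6$, and their values at $\rho=0$ are $1/2$ and $-1/8$. Since $B'=(u_1-u_2)/(1+\rho^2u_2)$, we get $B'(0)=5/8$ and $|B'|\le2.4$.

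Write $e^B=\sum b_j\rho^j$. Its derivative is bounded by $2.4\,e^{0.3}<3.24$. By Parseval's identity and the Cauchy–Schwarz inequality,
$$\Big|24\,\Theta(2)-\frac78\Big|\le\sum_{j\ge2}\frac{24|b_j|}{(4+j)!}\le3.24\Big[\sum_{j\ge2}\Big(\frac{24\cdot8^{j-1}}{j\,(4+j)!}\Big)^2\Big]^{1/2}.$$
The first number being squared is $2/15$, and successive ratios are at most $16/21$. The right side is therefore below $0.67<7/8$. ∎

Define $\mathcal N$ as the set of $\theta\in(0,\pi/2)$ for which (6) fails or $\Theta(2\cos\theta)=0$. By Lemma 3 it can accumulate only at $\pi/2$.

---

We shall compute the change of $\mathcal E$ near a complex singularity of the separatrix, following the strategy due to Lazutkin; see [BFGS]. The limit system there lives on the invariant set
$$\mathcal P=\{\xi_0=\xi_-=\epsilon_+=\epsilon_-=0\}$$
of the variables (3). Its Hamiltonian is $M^2/2+\nu^2e^{-2it}n_+^2/4$.

The spin component $m_+=M\sin\iota\,e^{i\gamma}$ commutes with $M$ and $n_+$, so it is conserved. Put
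$$s=\tfrac i{\sqrt2}\,\nu e^{-it}m_+,\qquad y=n_+/m_+,\qquad v=sy,\qquad{}'=i\,d/dt .$$
Then $s'=s$ and $s^2=-\frac12\xi_+M^2\sin^2\iota$. The equation $\dot{\vec n}=\vec M\times\vec n$ gives $y'^2=M^2y^2-2Ly+1$. So the Hamiltonian is
$$\tfrac12(M^2-v^2)=\tfrac12(y'/y)^2+L/y-1/(2y^2)-v^2/2,$$
and $\log y,\ y'/y$ are conjugate for the bracket $i\{\cdot,\cdot\}$. The equation of motion is a third Painlevé equation:
$$(\log y)''=L/y-1/y^2+v^2 .\tag{10}$$
The variables $x=1/v$ and $b=-s(y+y'+sy^2)$ are also conjugate. They satisfy
$$x'=1+x^2b,\qquad b'=-xb^2-Ls+s^2x,\tag{11}$$
with Hamiltonian $\hat H=b+x^2b^2/2+Lsx-s^2x^2/2$.

Comparing powers of $Z$ shows that (11) is the compatibility condition of the following form of the Lax pair of [JM]:
$$2Z\partial_Z\psi=\begin{pmatrix}Z-1+\frac bZ&x+\frac1Z\\[2pt]2b+2Ls+(b^2-s^2)(x-\frac1Z)&1-Z-\frac bZ\end{pmatrix}\psi,\qquad2\psi'=\begin{pmatrix}xb-\frac bZ&-\frac1Z\\[2pt]\frac{b^2-s^2}Z&\frac bZ-xb\end{pmatrix}\psi .\tag{12}$$
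Hence the trace $2\cos2\pi\sigma$ of the monodromy around $Z=0$ is a first integral.

Conjugate the first matrix so that its upper right entry becomes $1+v/Z$. Using $1-y'^2=y(2L-M^2y)$, all entries become polynomials in $y,y',M^2,s$. At $s=0$ the point $Z=0$ is Fuchsian, with exponents $\pm M/2$. Therefore $\mathcal I=2\sigma^2$, with $\sigma$ near $0$, is a first integral analytic in $p,k,\varphi,\xi_+^{1/2}$. It equals $p^2/2$ at $\xi_+=0$.

**Lemma 4.** *$\mathcal I$ is analytic in $\xi_+$, and $\mathcal I=h+O(r^N)$ on $\mathcal P$.*

*Proof.* The part of $\mathcal I$ odd in $\xi_+^{1/2}$ is itself an integral. Its terms of lowest weight would be independent of $\lambda$, yet they contain only odd harmonics. So this part vanishes.

The difference $\mathcal I-h$ vanishes at $\xi_+=0$ and has time derivative $O(r^N)$. Suppose its lowest part $F$ has weight $m<N-1$. The terms of weight $m$ in the derivative give $\partial_\lambda F=0$. So $F$ is a polynomial in $p$ and $\Xi=\xi_+e^{i\varphi}=\nu^2e^{iq}$, divisible by $\Xi$. The average of the terms of weight $m+1$ gives $p\,\partial_\Xi F=\frac12G\,\partial_pF$. The lowest power of $\Xi$ in this identity forces $F=0$. ∎

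Put $\tilde h=h+(\mathcal I-h|_{\mathcal P})$, a function of all the variables (3). It equals $h+O(r^N)$. Its time derivative is $O(r^N)$ and vanishes on $\mathcal P$, so
$$\frac{d\tilde h}{dt}=\epsilon_+\mathcal R+O\big((\nu^2+|\xi_-|+|\epsilon_-|+|\epsilon_+|^2)r^N\big),\qquad\mathcal R=O(r^N).\tag{13}$$
Here $\mathcal R$ is a function on $\mathcal P$. In the original coordinates, the terms linear in $\epsilon_+$ give
$$\epsilon_+\mathcal R=-\tfrac74\epsilon_+\{\mathcal I,v^2\}+\frac d{dt}\big(\epsilon_+\,O(r^2)\big).\tag{14}$$
We also use the Jacobi function $\mathcal J=k-H$, defined in the original coordinates. It satisfies $\dot{\mathcal J}=O((|\epsilon_+|+|\epsilon_-|)r^2)$.

The surface $\mathcal S=\{\mathcal I=0,\ \mathcal J=k_0\}\subset\mathcal P$ is parametrized by the coordinates $p,\varphi$ of (4), with $\Xi=-p^2/G+O(p^3)$. It carries two commuting vector fields: the motion $\mathsf D=i\,d/dt$, and $\partial=i\{\cdot,\mathcal I\}$. By (4) and Lemma 4,
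$$\partial p=-\tfrac12p^2+O(p^4),\qquad(\mathsf D-\partial)p=O(p^N),\qquad(\mathsf D-\partial)\varphi=2i+O(p^N).$$
The 1-form equal to $1$ on both fields is closed. By these formulas it differs from $d(2/p)$ by $O(1)dp+O(p^N)d\varphi$, which is holomorphic at $p=0$ and has no period. So the form is $d\zeta$, with $\zeta=2/p+O(p)$.

In the coordinates $(\zeta,s)$ we have $\partial=\partial_\zeta$ and $\mathsf D=\partial_\zeta+s\partial_s$. The motions are $s=s_0e^\zeta$.

**Lemma 5.** *Let $\Gamma$ be the path $\zeta=\mathrm{const}-R-\log(1+|\ell|/R)-i\ell$, $\ell\in\mathbb R$, with $R$ large, and let $|s_0|\asymp e^R/R$. The coefficient of $s_0^{-1}$ in*
$$\int_\Gamma\big(s\,\partial_\zeta v^2\big)\big|_{s=s_0e^\zeta}\,d\zeta$$
*is $\Theta(L)$ times a continuous nonvanishing function of $k_0$.*

*Proof.* Put $\Omega=s\zeta$, so that $\Omega^2=8G^{-1}\sin^2\iota\,e^{-i\varphi}+O(p)$. For $\Omega$ in any fixed annulus and $\zeta$ large, $y$ is analytic in $1/\zeta$ and $\Omega^2$, with
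$$y=\frac8{L\Omega^2}+\frac L4+\mathrm{const}\,\Omega^2+O(1/\zeta).\tag{15}$$
Along $\Gamma$ we have $|\Omega|\asymp1$, so the integrand is $O(\zeta^{-4})$.

*Reduction to the poles of $y$.* On an annulus of small radius put $\chi=1/y=sx$. Equations (11) give
$$(\mathsf D-1)^2\chi=2\hat H\chi-3L\chi^2+2\chi^3,\qquad\mathsf D\hat H=L\chi-\chi^2,$$
where $2\hat H=(1+y'/y)^2-v^2+2L\chi-\chi^2$.

Expand $(\chi,\mathsf D\chi,\hat H)$ in powers of $1/\zeta$ at fixed $\Omega$. By (15) the leading term is holomorphic in the disc bounded by the annulus, with value $(0,0,\frac12)$ at $\Omega=0$. By induction each further term solves a linear system $\Omega\partial_\Omega\mathbf u=\mathbf A(\Omega)\mathbf u+\mathbf f(\Omega)$ with data holomorphic in the disc. The eigenvalues of $\mathbf A(0)$ are $0,0,2$. A single valued solution of such a system is meromorphic at $0$, and a pole would require a negative eigenvalue. So every term is holomorphic in the disc.

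Hence $\chi$ and $\hat H$ extend holomorphically to small $(1/\zeta,\Omega)$. By Weierstrass preparation, $\chi$ is a unit times $\Omega^2-\zeta^2s_1(\zeta)^2$, where $\zeta^2s_1^2$ is holomorphic and vanishes at $\zeta=\infty$.

By (10), $v^2=-\mathsf D^2\log\chi-L\chi+\chi^2$. So the coefficient of $s^{-2}$ in $v^2$ is $(\partial_\zeta-2)^2s_1^2$. Comparison with (15) gives $s_1^2\sim16L^{-2}\zeta^{-4}$. Close $\Gamma$ to the right and integrate by parts. The required coefficient becomes
$$\pm\oint e^{-\zeta}s_1^2\,d\zeta,\tag{16}$$
taken over a large circle.

*Location of the poles.* We have $x'^2=1+x^2(2\hat H-2L\chi+\chi^2)$, and $x$ is odd in $s$. Choose the sign of $s_1$ so that $x'=1$ at $s=s_1$. Then $b=(2\hat H-2L\chi+\chi^2)/(x'+1)$ is regular there, and tends to $1/2$ as $\zeta\to\infty$. Differentiating $x(\zeta,s_1)=0$, with $\mathsf Dx=1$ and $\partial_\zeta x=\partial_b\mathcal I$, gives
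$$\frac{d\zeta}{d\log s_1}=1-\frac1{\partial_b\mathcal I}.\tag{17}$$

At $x=0$ the first system in (12) reduces to a doubly confluent Heun equation for $f=Z^{1/2}\psi_1$:
$$4(Z\partial_Z)^2f=\big(Z^2+2Z+2b+2Ls/Z+s^2/Z^2\big)f .$$
Its Floquet problem is solved by continued fractions, as in [LN]. Substituting $f=e^{Z/2+s/(2Z)}\sum f_jZ^j$, with $j\in\sigma+\frac12+\mathbb Z$, gives
$$\big(j^2-\tfrac{b+s}2\big)f_j+(j-1)f_{j-1}-s\big(j+\tfrac{1+L}2\big)f_{j+1}=0 .$$
The series converges exactly when $(f_j)$ is the minimal solution at both ends. Put $\rho^2=Ls/4$ and $\mu=(b+s)/2-\frac14-\sigma^2$. Eliminating all but the two central coefficients turns this condition into $\Phi=0$, with $\Phi$ as in (8).

On $s=s_1(\zeta)$ we have $\sigma=0$ and $\mu\to0$. There $\rho$ is a local coordinate at $\zeta=\infty$, and we choose its sign so that $\mu\sim\rho$. Since $\pm\sigma$ are exponents together, the solution $\mu(\sigma)$ of $\Phi=0$ is even. From $\mathcal I=2\sigma^2$ we get
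$$\frac1{\partial_b\mathcal I}=1+\frac{\partial\mu}{\partial(\sigma^2)}=1-\frac{\Phi_{\sigma\sigma}}{2\Phi_\mu}.$$
By (17) and (9), $\zeta=\mathrm{const}+1/\rho-B(\rho)$, with a constant continuous in $k_0$. Finally (16) is a nonzero multiple of $\oint e^{-\zeta}d(\rho^4)$, which selects the coefficient of $\rho^{-4}$ in $e^{-\zeta}$. ∎

---

We return to real motions. Let $Q_0$ be a real point with $x_u=-\delta_1$, $x_s=O(\nu^N)$ and slow coordinates $(k_0,\gamma_0)$. Evaluate $g$ and $X$ at $k_0$. Define the pendulum clock $\tau(q)$ by $\tan(q/4)=-e^{g\nu\tau}$. Its value $\tau_0<0$ at $Q_0$ is of order $1/\nu$.

**Lemma 6.** *The motion leaving $Q_0$ at time $\lambda$ is back in the domain of Lemma 2 at time $\lambda-2\tau_0$. Uniformly in $Q_0$ and $\lambda$, the function $\mathcal E$ has then changed by*
$$\epsilon\,\nu^{-2}e^{-X}\Big[\mathrm{Re}\big(A(k_0)e^{i(\lambda-\tau_0-2\gamma_0)}\big)+o(1)\Big].\tag{18}$$
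*Here $A$ is $\Theta(L)$ times a continuous nonvanishing function.*

*Proof.* Keep $Q_0$ fixed and allow $\epsilon$ to be complex. Let $\mathcal F^z$ be the flow of $\mathcal E$. For $|z|\le X$ it changes $|P|+|q|+\nu$ by a bounded factor, so it is defined at points with $|P|+|q|=O(\delta_1)$.

Start the true system from $\mathcal F^zQ_0$ at time $\lambda$, with $|\mathrm{Im}\,\lambda|\le1$. Follow it to time $\lambda-2\tau_0$, and then apply $\mathcal F^{-z}$. Call the result $\Psi(z,\lambda)$. Fix $R$ large and write
$$z=i(X-d+\log\nu d),\quad d\ge R,\qquad Y=X-R+\log\nu R .$$

*Step 1: $\Psi$ is analytic and bounded for $z\in i[0,Y]$ and $|\epsilon|\le\nu^3$.* Use the time path
$$t=t_*+\ell-i\big(d+\log(1+|\ell|/d)\big),\qquad|\ell|\le|\tau_0|,\qquad t_*=\lambda-\tau_0-z+iX .$$
Join it to the initial and final times by vertical segments, which have bounded length. Put
$$r=\frac1{d+|\ell|}\ge\frac\nu C,\qquad\varsigma=\tau(q)-iX-(t-t_*).$$
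Constants below may depend on $\delta_1$ but not on $R$.

Assume that, up to some point of the path, $r|\varsigma|$ and $|k-k_0|$ are small, $|\gamma-\gamma_0|\le1$, and $p=O(r)$. Since $e^{iq/2}=-\coth(g\nu(\tau-iX)/2)$, we have
$$|e^{iq/2}|\asymp|\sin(q/2)|\asymp|e^{-it}|\asymp r/\nu .$$
So $\mathrm{Im}\,\varphi$ is bounded, and
$$\xi_+=O(r^2),\qquad\xi_-=O(\nu^2),\qquad\epsilon_+=O(\epsilon r/\nu),\qquad\epsilon_-=O(\epsilon).$$
Thus (4) and (13) apply. Initially $\tilde h=\nu^2E(k_0)+O(\nu^4)$.

Let $\alpha=0$ for $\ell\le0$, and $\alpha=(\nu^2+|\epsilon|/\nu)R^{-2}$ for $\ell>0$. For $|\epsilon|\le\nu^2$, integrating (13) and the equation for $\mathcal J$ gives
$$h=\nu^2E(k_0)+O(r^4+\alpha),\qquad k=k_0+O(r^2+\alpha).$$
By (4), $\dot q^2=2(h-\nu^2\bar V)+O(r^4)$, because the terms of weight three cancel. Therefore
$$\dot q^2=4\nu^2g^2\sin^2(q/2)+O(r^4+\alpha),\qquad\dot\varsigma=O(r^2+\alpha r^{-2}).$$
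The same computation along $\mathcal F^z$ gives $\varsigma=O(\nu)$ at the start. Also $\dot\gamma=O(r^2)$ and $p=\dot q+O(r^2)$. Hence
$$\varsigma=O(r),\qquad\gamma-\gamma_0=O(r)\qquad\text{for }\ell\le0 .\tag{19}$$
For $\ell>0$ we get $r\varsigma=O(R^{-2}+\alpha r^{-2})$ and $\gamma-\gamma_0=O(1/R)$.

For $R$ large these bounds improve the assumptions in two cases:

(a) $|\epsilon|\le\nu^3$, on the whole path;

(b) $|\epsilon|\le\nu^2$ and $d=R$, on the part $\ell\le\nu^{-1/2}$.

By continuity they hold throughout in both cases. In case (a) the final point has $|P|+|q+2\pi|=O(\delta_1)$, which proves the claim.

*Step 2: only the first harmonic matters.* In the norm $|\delta p|/r+|\delta q|+|\delta w|$, the variational equations have coefficients $O(r)$. Since $\int r|dt|=O(\log(1/\nu))$, the derivative of the passage is $O(\nu^{-C})$. At both ends the true system agrees with that of $\mathcal E$ up to the remainder of Lemma 2. So
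$$(\partial_z+\partial_\lambda)\Psi=O(\nu^{-C}e^{-10\bar X}).$$
For $m>0$ the Fourier coefficients in $\lambda$ therefore satisfy
$$\Psi_m(0)=e^{-mY}\Psi_m(iY)+O(e^{-m}\nu^{-C}e^{-10\bar X}).$$
The same holds for $F=\mathcal E(\Psi)-\mathcal E(Q_0)$. For real $\epsilon$, negative $m$ follow by conjugation.

The loops $\lambda\mapsto(Q_0,\lambda)$ and $\lambda\mapsto(\Psi(0,\lambda),\lambda-2\tau_0)$ have the same Poincaré–Cartan integral. So $2\pi F_0(0)$ equals $\oint_\Psi(p\,dq+k\,d\gamma)$, up to $O(e^{-10\bar X})$. This integral is quadratic in the nonzero harmonics of $\Psi$. We conclude that
$$F(0,\lambda)=2e^{-Y}\mathrm{Re}\big(F_1(iY)e^{i\lambda}\big)+O(e^{-2Y}).\tag{20}$$

*Step 3: the first harmonic.* Take $z=iY$ and $\lambda$ real. Let $F^{in}$ be the change of $\tilde h$ up to $\ell=\nu^{-1/2}$. By (b) it is analytic in $|\epsilon|\le\nu^2$. By (a), $F-F^{in}=O(\nu^N)$ for $|\epsilon|\le\nu^3$.

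At $\epsilon=0$ both functions have period $\pi$ in $\lambda$, so their first harmonics vanish. (The same parity is used in [Gu].) Schwarz's lemma gives $F_1-F_1^{in}=O(\epsilon\nu^N)$.

On the circle $|\epsilon|=\nu^2$, (13) gives
$$\frac\nu\epsilon F^{in}=\int\nu e^{-it}\mathcal R\,dt+O(\nu).\tag{21}$$
Let $\nu\to0$ along any sequence for which $k_0$ and the phases converge. On compact ranges of $\ell$, a subsequence of the orbits converges to a motion on $\mathcal S$.

We identify this motion by letting $\ell\to-\infty$. By (19) and (4),
$$m_+\to2\sin\iota\,e^{i\gamma_0},\qquad\dot q=\frac{2i}{t-t_*}+O(r^3),\qquad\frac2p=\frac2{\dot q}-\partial_p\log(a_+a_0)+O(r),$$
where $\iota$ and the derivative are taken at $p=0$, $k=k_0$. So the limit motion is
$$s=i\sqrt2\,\sin\iota\;\nu e^{i(\gamma_0-t)},\qquad\zeta=-i(t-t_*)-\partial_p\log(a_+a_0).$$
Its parameter $s_0$ is $R^{-1}e^Re^{-i(\lambda-\tau_0-\gamma_0)}$ times a nonvanishing function of $k_0$.

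Dominated convergence applies to (21), since $\mathcal R=O(r^N)$. The total derivative in (14) integrates to zero, and $\{\mathcal I,v^2\}=i\partial_\zeta v^2$. Lemma 5 now gives
$$\frac\nu\epsilon F_1^{in}=\tfrac12Re^{-R}A(k_0)e^{-i(\tau_0+2\gamma_0)}+o(1).$$
The left side is analytic in $|\epsilon|\le\nu^2$, so the estimate extends to the disc by the maximum principle.

Since $c>3/2$, the physical eccentricity satisfies $\epsilon\le\nu^3$. Substitution in (20) gives (18); the term $O(e^{-2Y})$ is negligible because $\epsilon$ is a power of $\eta$. ∎

---

The turns will be joined by a topological argument, a variant of the method of windows [ZG]. Call a compact metric space with two pairs of disjoint closed faces $(A_1,B_1)$, $(A_2,B_2)$ *essential* if every continuous map $(f_1,f_2)$ to $\mathbb R^2$ with $f_i<0$ on $A_i$ and $f_i>0$ on $B_i$ has a zero. A rectangle is essential by the Poincaré–Miranda theorem, and an essential space is nonempty.

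Suppose a continuous function $F$ is at most $a$ on $A_1$ and at least $b>a$ on $B_1$. Then $F^{-1}[a,b]$ is essential, with $F^{-1}(a),F^{-1}(b)$ as first pair and the traces of $A_2,B_2$ as second pair. To see this, extend a given $(f_1,f_2)$ by Tietze's theorem. Keep $f_1<0$ on $\{F\le a\}$, $f_1>0$ on $\{F\ge b\}$, and the signs of $f_2$ on $A_2,B_2$. A zero of the extension lies in $F^{-1}[a,b]$. We call this operation a *cut*.

**Proof of Theorem 1 and of (2).** In this proof, energy means $\mathcal E/\nu^2$.

*The motion inside the box.* We use Fenichel's theorem [F]: a normally hyperbolic manifold of equilibria persists under small smooth perturbations, together with its local stable and unstable manifolds, with any finite smoothness and smooth dependence on the perturbation. By (7), the flow of $\mathcal E$ has a locally invariant cylinder $\Lambda$ which is $O(\nu^N)$-close, with its derivatives, to $x_u=x_s=0$.

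For a true orbit in $\mathcal B$, the distances to the stable and unstable manifolds of $\Lambda$ obey equations like (7), with forcing $O(\nu^{-C}e^{-10\bar X})$. So the orbit is within $e^{-9\bar X}$ of $\Lambda$, except during an initial and a final stretch of length $O(\nu^{-2})$.

On $\Lambda$ the area form is $(1+o(1))dk\wedge d\gamma$, and the energy is
$$E_\Lambda=E^\natural(k)+2\epsilon^2(c_1+c_2)\cos2\gamma+o(\epsilon^2),\qquad E^\natural=E+o(1).$$
These estimates hold with derivatives. Let $k_*$ now denote the critical points of $E^\natural$. By (6), near $k_*$ this system is close to a pendulum in the variables $((k-k_*)/\epsilon,\gamma)$. Modulo $\pi$ it has one island, centered near some $\gamma_c\in\{0,\pi/2\}$. All other regular level curves go around the cylinder.

Let $T$ be the period of a level curve, as a function of its energy.

- Away from the $k_*$, $\nu^2T$ tends to $2\pi/|E'|$ with derivatives. By (5), $T$ has at most one critical point, and it is nondegenerate.
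- On rotational curves near $k_*$, $|T'|\ge1$. This follows by differentiating the period integral, since $E''(k_*)\ne0$.
- Just inside the separatrix of an island, $T$ diverges logarithmically, and again $|T'|\ge1$.

*The chain.* Put $\Delta=\epsilon e^{-\bar X}$. Choose $O(1/\Delta)$ successive level curves $\Gamma_j$, with energies satisfying $|E_{j+1}-E_j|\le\Delta$, leading from slightly before $\iota_0$ to slightly beyond $\iota_1$. The first is taken away from the $k_*$. Keep the energies at distance at least $\Delta/2$ from that of a nearby separatrix or critical point of $T$. Cross each $k_*$ with three curves: a rotation on the near side, a libration, and a rotation on the far side.

Let $I_j=[E_j-\Delta/4,E_j+\Delta/4]$. On $I_j$ the period is monotone, is $O(\nu^{-C})$, and varies by a factor $1+o(1)$. Its values at the two ends differ by at least $\Delta d_j$, where $d_j=\min(1,\inf_{I_j}|T'|)$. By the three properties above,
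$$\sum_j1/d_j\le C\Delta^{-1}\log(1/\Delta).\tag{22}$$
Angle variables on these curves have derivatives $O(\nu^{-C}/\Delta)$. So the remainder of Lemma 2 is negligible for times up to $\nu^{-C}\Delta^{-2}$. During a stay of such a length $t$ in $\mathcal B$, an orbit makes $t/T+O(1)$ revolutions. We count revolutions by $\gamma$, or for a libration by the polar angle about the center of the rescaled island.

On each $\Gamma_j$ choose an arc whose ends correspond to opposite signs of $D$ in Lemma 1. Near $k_*$ take the arc $|\gamma-\gamma_c|\le\pi/4$, on the far side in the case of a libration.

On such an arc $|k-k_*|\ge\epsilon/C$. During one turn along the separatrix and the adjacent stretches, $k$ changes by $O(\epsilon^2)$ and $\gamma$ by $O(|k-k_*|)+o(1)$. An orbit that leaves over the arc and returns with energy in $I_{j+1}$ is therefore near $\Gamma_{j+1}$, and not near another component of that energy level.

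*The induction.* We construct nested essential sets $\mathcal K_j$ of initial data with these properties.

1) Their orbits make the $j$-th arrival at $x_s=-\delta_1$ near $\Gamma_j$, with energy in $I_j$.

2) Over $\mathcal K_j$, the arrival time varies by $O(1/\nu)$ and the lifted angle $\gamma$ by $O(1)$.

3) On the first pair of faces, $x_u$ has opposite signs and $|x_u|\ge\nu^{N_0+2}$.

4) On the second pair, the energy equals the two ends of $I_j$.

For $\mathcal K_0$, fix $t$ and $\gamma$, take the rectangle $|x_u|\le\nu$ with energy in $I_0$, and solve for $k$. Given $\mathcal K_j$, put $t_j=\nu^{-C_1}/(\Delta d_j)$ with $C_1$ large, and make four cuts.

*First cut.* Consider the time spent in $\mathcal B$, truncated at $3t_j$, and set it equal to $3t_j$ for orbits that leave through $x_u=+\delta_1$. Exits are transversal, so this function is continuous. By (7) it is $O(\nu^{-2})$ on one face of the first pair and $3t_j$ on the other. Cut it to $[t_j,2t_j]$. All remaining orbits leave through $x_u=-\delta_1$ with $x_s=O(\nu^N)$, so Lemma 6 applies to them.

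*Second cut.* The numbers of revolutions made before crossing $q=-\pi$ differ by a factor $2+o(1)$ between the two new faces. Cut the lifted angle at this crossing to one lift of the chosen arc. This fixes the number of revolutions at $n+O(1)$, for some $n\asymp t_j/T$.

*Third cut.* The exit time is now a constant plus $nT+O(\nu^{-C})$. Between the two faces of the second pair it differs by at least $n\Delta d_j-O(\nu^{-C})$, which exceeds any given power of $1/\nu$ when $C_1$ is large. The same is then true of the lifted phase $\lambda-\tau_0-2\gamma_0+\arg A(k_0)$. Cut this phase to an interval $[2\pi m,2\pi m+\pi]$.

*Fourth cut.* By (18) and $\Theta(L)\ne0$, the energy rises by more than $2\Delta$ on one of the two new faces and falls by more than $2\Delta$ on the other. Cut the new energy to $I_{j+1}$.

Call the result $\mathcal K_{j+1}$. Properties 1, 2 and 4 hold by construction. For property 3, note that the orbits reach $q=-\pi$ within $O(\nu^N)$ of the graph $P^u$, with $E^u=E_j+O(\nu^N)$. There $P-P^s$ equals $-\nu D$ times a positive factor of order one, up to $O(\nu^N)$. On the first pair of faces, Lemma 1 gives it opposite signs and modulus at least $\nu^{N_0+1}/C$. Approximate invariance of $P^s$ preserves its sign and order of magnitude until arrival, provided $N$ is large compared with $N_0$.

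The last set $\mathcal K_j$ is nonempty. Any of its orbits passes from $\iota_0$ to $\iota_1$ with $p=O(\nu)$. By (22), its duration is at most
$$\sum_j3t_j\le\nu^{-C}\Delta^{-2}\le\nu^{-C'}e^{2\bar X}.$$
The enlargement of $\mathcal L$ was arbitrarily small, so (2) follows. ∎

**Proof of the lower bound in Theorem 2.** We use Neishtadt's theorem [N]. In an analytic Hamiltonian system with one fast angle and ratio of time scales $\nu$, a canonical change $O(\nu)$-close to the identity removes that angle up to $O(e^{-C'/\nu})$.

Apply it first to $\lambda$. For exponentially long times, $P^2/2+U+G\cos q$ stays within $o(1)$ of a constant $\bar E$, which lies in a bounded set. At that energy the action of the pendulum is
$$\sqrt{G(k)}\;\mathcal A\Big(\frac{\bar E-U(k)}{G(k)}\Big),$$
where $\mathcal A$ is the action of the standard pendulum. The argument of $\mathcal A$ is algebraic in $k$. It is nonconstant, because $U$ is a nonconstant polynomial and $G$ is not a polynomial. The function $\mathcal A$ is not algebraic, since its derivative diverges logarithmically at the separatrix.

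So $\mathcal L$ contains an interval on which the argument avoids $\pm1$ and the action is strictly monotone in $k$. There the angle of the pendulum is fast with respect to $w$, again with ratio $\nu$. A second application of the theorem shows that the action changes by $o(1)$ during a time $e^{C'/\nu}$, with a smaller $C'$. The motion cannot cross the interval in that time. The constants are uniform in $\bar E$ by compactness. ∎

---

A final comment concerns the fast terms of (1). Near the complex singularity they are as large as the pendulum term, so the Melnikov integral does not give the coefficient in (18). They can be handled because the limit system (10) has the exact integral $\mathcal I$. This makes the contribution of the circular problem to (13) of order $\nu^2$, small enough for complex orbits to return to the saddle. The eccentricity then acts as a regular perturbation.

We have not decided whether $\Theta$ has any zero in $(0,2)$, whether drift persists for $c\le3/2$, or what the sharp coefficient in (2) is.
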